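\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\e{\varepsilon}
\def\ba{\mathbf a}
\def\bN{\mathbf N}
\def\bG{\mathbf G}
\def\cA{\mathcal A}
\def\sd{\mathsf d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal partial regularity in the Alt--Phillips problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonnegative solutions of $\Delta u=u^{\gamma-1}$ in $\R^n$, with $\gamma\in(\frac23,2)$ and $\gamma\neq1$. We prove that the free boundary is a real analytic hypersurface outside a closed set of Hausdorff dimension at most $n-2$. This bound is optimal, and no minimality or stability is assumed.

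The main step is a unique continuation theorem at the points where two sheets of the free boundary meet. It shows that the sheets cannot have contact of infinite order unless they coincide.
\end{abstract}

\maketitle

\section{Introduction}

The Alt--Phillips problem \cite{Phi83,AP86} concerns nonnegative critical points of the energy
\[
J(u)=\int_D {\textstyle\frac12}|\nabla u|^2+{\textstyle\frac1\gamma}u^\gamma,\qquad \gamma\in(0,2),
\]
where $D\subset\R^n$ is open and $n\geq2$. They satisfy
\begin{equation}\label{eq u}
\Delta u=u^{\gamma-1}\quad\textrm{in}\quad\{u>0\},
\end{equation}
and the central question is the regularity of the free boundary $\partial\{u>0\}\cap D$. The case $\gamma=1$ is the obstacle problem. The natural homogeneity is $\beta=\frac2{2-\gamma}$, and up to rotations there are two nonzero homogeneous solutions of one variable,
\[
c_\gamma(x_n)_+^\beta\qquad\textrm{and}\qquad c_\gamma|x_n|^\beta,\qquad\textrm{where}\quad c_\gamma^{\gamma-2}=\beta(\beta-1).
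\]
A free boundary point is \emph{regular} if some blow-up is of the first kind. We call it a \emph{two-plane point} if some blow-up is of the second kind. The following is known.
\begin{enumerate}
\item Near regular points the free boundary is $C^{1,\alpha}$ \cite{AP86,DS21}. Restrepo and Ros-Oton \cite{RR} proved that it is $C^\infty$ there for every $\gamma\in(0,2)$; see also \cite{FK,AKS,CT25}.
\item If $\gamma<1$ and $u$ \emph{minimizes} $J$, there are no two-plane points. The other points form a set of dimension at most $n-3$, and at most $n-4$ if $\gamma\leq\frac23$ \cite{FR26}.
\item If $\gamma\geq1$, every solution is a minimizer, and two-plane points may fill a set of dimension $n-1$. The set of non-regular points is $(n-1)$-rectifiable \cite{Caf98,Bon01}. Its blow-ups and finer structure are studied in \cite{FS19,FZ} for $\gamma=1$, and in \cite{CT26,SB26} for $\gamma>1$.
\end{enumerate}

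These results leave a basic question open: \emph{is the free boundary a smooth hypersurface near almost every point?} Near a two-plane point it looks like two close sheets, which might merge and separate along a Cantor set of positive $\mathcal H^{n-1}$ measure. To our knowledge this had not been ruled out for $\gamma>1$. For $\gamma<1$, where the sheets can also be joined by many small necks, it had been ruled out only under assumptions such as minimality.

We answer the question for all $\gamma>\frac23$ other than $\gamma=1$.

\subsection{Main result}

By a \emph{solution} we mean a continuous $u\geq0$ which satisfies \eqref{eq u} and for which $u^{1/\beta}$ is locally Lipschitz. This is the optimal regularity in the problem. The class contains all minimizers \cite{Phi83,AP86} and the solutions considered in \cite{RR}.

\begin{theorem}\label{thm 1}
Let $\gamma\in(\frac23,2)$, $\gamma\neq1$, and let $u$ be any solution in an open set $D\subset\R^n$. Then there is a relatively closed set $\mathcal S\subset\partial\{u>0\}\cap D$ such that
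\begin{itemize}
\item The free boundary is a real analytic hypersurface near each of its points outside $\mathcal S$.
\item The Hausdorff dimension of $\mathcal S$ is at most $n-2$.
\end{itemize}
\end{theorem}

The bound is optimal for every $\gamma$, since a multiple of $(x_1^2+x_2^2)^{\beta/2}$ is a solution.

For the obstacle problem, a description of this precision was obtained in the plane by Sakai \cite{Sak91,Sak93}, using complex analysis. In higher dimensions Franceschini and Zato\'n \cite{FZ}, building on \cite{FS19}, proved that the singular set is \emph{contained} in a $C^\infty$ hypersurface, up to a set of dimension $n-2$. Theorem \ref{thm 1} says that the free boundary \emph{is} a hypersurface. In the obstacle problem such a statement is false for $C^\infty$ right-hand sides \cite{Sch77}, and accordingly our proof uses the analyticity of the equation.

\subsection{Two-plane points}

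We work with the function $w$ defined by $u=c_\gamma w^\beta$, which solves
\begin{equation}\label{eq w}
w\Delta w=\frac s2\big(1-|\nabla w|^2\big)\quad\textrm{in}\quad\{w>0\},\qquad s:=\frac{2\gamma}{2-\gamma}.
\end{equation}
Our assumption on $\gamma$ reads $s>1$, $s\neq2$. Theorem \ref{thm 1} follows from the next result.

\begin{theorem}\label{thm 2}
Let $s>1$, $s\neq2$, and let $0$ be a two-plane point of a solution $w$. Then, after a rotation,
\begin{equation}\label{eq decay intro}
\big|w(x)-|x_n|\big|\leq C|x|^{5/4}\quad\textrm{near }0.
\end{equation}
Moreover, one of the following holds.
\begin{itemize}
\item[(i)] Near $0$, the set $\{w=0\}$ is a real analytic hypersurface.
\item[(ii)] There is a nonzero homogeneous polynomial $P$ on $\R^{n-1}$, of degree $k\geq2$, such that $P(y')=o(|y|^k)$ as $y=(y',y_n)\to0$ along two-plane points.
\end{itemize}
\end{theorem}

The polynomial $P$ is the leading term of the distance between the two sheets. For $\gamma>1$, uniqueness of blow-ups as in \eqref{eq decay intro} belongs to the line of work in \cite{Bon01,CT26,SB26}. The main content of the theorem is the alternative (i)--(ii).

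\subsection{Strategy of the proofs}

Near a two-plane point, the level set $\{w=z\}$ contains two graphs $x_n=\pm(z+v^\pm(x',z))$. Both functions $v^\pm$ solve a quasilinear equation with weight $z^s$, as long as $z$ exceeds the size of the necks. We measure by a single function $m(x')$ the size of the necks together with the distance between the sheets, and write $\delta(B)=\sup_Bm$. Alternative (i) holds when $m\equiv0$ near $0$.

Unique continuation at branch points is usually proved with a frequency function, as in \cite{FSV}. Here the sheets live on opposite sides of an unknown curved hypersurface, so their difference solves no convenient equation. We rely instead on three facts.

\begin{itemize}
\item[(a)] Since $s>1$, the plane $\{z=0\}$ has zero capacity for the weight $z^s$. Hence, in each ball $B$, the functions $v^\pm$ are close to exact solutions $v_B^\pm$ without necks. Away from $\{z=0\}$ the error is \emph{superlinear} in $\delta(B)$.
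\item[(b)] Since $s\neq2$, a Liouville theorem shows that necks cannot be larger than the separation $d_B=(v_B^++v_B^-)(\cdot,0)$.
\item[(c)] The function $d_B$ is analytic, and its Taylor series converges on \emph{almost all} of $B$.
\end{itemize}

Because of (c), the gain in (a) can be iterated many times between two concentric balls. This gives
\begin{equation}\label{eq three intro}
\delta({\textstyle\frac12}B)\leq\max\big\{\delta({\textstyle\frac18}B)^{c_*},\ \delta(B)^K\big\},
\end{equation}
where $c_*>0$ is fixed and $K$ is as large as we like. A sliding argument based on \eqref{eq three intro} then shows that $m$ cannot vanish to infinite order unless it vanishes identically.

To prove (c) we use the parameter trick for analyticity \cite{Ang90}, which was applied to regular points in \cite{FK}. In order to reach almost the full radius, we combine it with complex dilations of large angle, an idea from spectral theory \cite{AC71}.

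Fact (a) fails for $\gamma\leq\frac23$, the threshold which also appears in the linear theory of \cite{RR}. Fact (b) fails for $\gamma=1$, where $w=(x_n^2+1)^{1/2}$ is a solution. We do not know whether Theorem \ref{thm 1} holds for these exponents.

\subsection{Organization of the paper}

Section \ref{sec2} collects the facts on blow-ups and proves the Liouville theorem. In Section \ref{sec3} we prove (c), and in Section \ref{sec4} we prove (a) and (b). Theorem \ref{thm 2} is proved in Section \ref{sec5} and Theorem \ref{thm 1} in Section \ref{sec6}. Section \ref{sec7} contains a Schauder lemma.

\subsection{Notations and conventions}

Throughout, $s>1$, $s\ne2$, and
\[
\sigma:={\textstyle\frac12}\min\{1,\,s-1,\,|s-2|\}.
\]
A solution is a locally Lipschitz function $w\geq0$ satisfying \eqref{eq w}, and $L$ denotes a bound on its Lipschitz constant. Constants $C,c$ depend only on $n,s,L$, and on $\kappa$ when this parameter is present.

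We write $x=(x',x_n)$ or $(x',z)$, and denote balls of $\R^{n-1}$ by $B'_r(y')$. If $B=B'_r(y')$, then $tB=B'_{tr}(y')$ and
\[
B^+=\{(x',z):|x'-y'|^2+z^2<r^2,\ z>0\}.
\]
We abbreviate $B_r^+=(B_r')^+$. The spaces $L^2_s$ and $H^1_s$ are taken with respect to $z^s\,dx'dz$. Weak solutions in $B^+$ are tested against all functions of $H^1_s$ which vanish on the curved part of $\partial B^+$. Since $s>1$, the space $C_c^\infty(B^+)$ is dense in this class.

\section{Blow-ups and first estimates}\label{sec2}

The class of solutions is invariant under $w\mapsto w(x_0+r\,\cdot)/r$. By interior estimates, a locally uniform limit of $L$-Lipschitz solutions is a solution, and the convergence is smooth where the limit is positive. The next lemma is classical for minimizers \cite{AP86,Wei99,Mod85}, and we check that it holds in our class.

\begin{lemma}\label{lem basic}
Let $w$ be a solution.
\begin{enumerate}
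\item If $x_0\in\overline{\{w>0\}}$ and $B_r(x_0)\Subset D$, then $\sup_{B_r(x_0)}w\geq cr$.
\item The function
\[
\mathcal W(r)=r^{-n-s}\int_{B_r(x_0)}w^s(1+|\nabla w|^2)-\frac1\beta\, r^{-n-s-1}\int_{\partial B_r(x_0)}w^{s+2}
\]
is nondecreasing. It is constant only if $w$ is $1$-homogeneous about $x_0$.
\item If $w$ is defined and Lipschitz in all of $\R^n$, then $|\nabla w|\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $w(x_0)>0$. Let $c_1=\frac1{2n+1}$. At a positive interior maximum of $w^2-c_1|x-x_0|^2$ we would have $|\nabla w|^2\leq c_1$, and thus $2nc_1\geq\Delta(w^2)\geq s(1-c_1)$, which is false. So the maximum is attained on $\partial B_r(x_0)$.

(2) In $\{w>0\}$ we have
\[
\dv\Big(w^s\big((1+|\nabla w|^2)I-2\nabla w\otimes\nabla w\big)\Big)=0,\qquad \dv(w^{s+1}\nabla w)=w^s\Big(\beta|\nabla w|^2+\frac s2\Big).
\]
Multiplying by a cutoff $\chi(w/\e)$ produces errors $O(\e^{s-1})$, so both identities hold across $\{w=0\}$. Testing the first one with $x-x_0$ and using the second gives
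\[
\mathcal W'(r)=2r^{-n-s-2}\int_{\partial B_r(x_0)}w^s\big((x-x_0)\cdot\nabla w-w\big)^2 .
\]

(3) Let $M=\sup|\nabla w|>0$. Rescale by the factor $w(x_k)$ around points $x_k$ with $|\nabla w(x_k)|\to M$. In the limit we get a solution with $w(0)=1$ for which some directional derivative $w_e$ attains its maximum $M=|\nabla w(0)|$ at $0$. Differentiating \eqref{eq w} gives $0\geq\Delta w_e(0)=\frac s2M(M^2-1)$.
\end{proof}

The quantity $\mathcal W(r)$ passes to limits of $L$-Lipschitz solutions. Hence blow-ups at free boundary points are nonzero $1$-homogeneous solutions. We write $\Theta(x_0)=\mathcal W(0^+)$, and denote by $\Theta_2$ its value at two-plane points.

\begin{proposition}\label{prop known}
Near a regular point, the free boundary is smooth, $w$ is smooth up to it, and $|\nabla w|=1$ on it. The free boundary points which are neither regular nor two-plane points form a set of Hausdorff dimension at most $n-2$.
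\end{proposition}

\begin{proof}
We first check the condition $|\nabla w|=1$ in the viscosity sense. Let $\psi$ be smooth with $\nabla\psi(x_0)=\theta e_n$, $\theta>0$, where $x_0$ is a free boundary point, and let $w_0$ be a blow-up at $x_0$. If $\psi_+$ touches $w$ from below at $x_0$, then $\theta\leq1$ by Lemma \ref{lem basic}(3).

Suppose that $\psi_+$ touches from above and $\theta<1$. Then $0\not\equiv w_0\leq\theta(x_n)_+$, and we may take $\theta$ minimal in this inequality. Translating and rescaling $w_0$, we obtain in the limit a solution which touches $\theta x_n$ from below at $e_n$. There its Laplacian is nonpositive and its gradient has norm $\theta<1$. This contradicts \eqref{eq w}.

By \cite{DS21}, a viscosity solution with $(x_n-\e)_+\leq w\leq(x_n+\e)_+$ in $B_1$, for $\e$ small, has a $C^{1,\alpha}$ free boundary in $B_{1/2}$. By Lemma \ref{lem basic}(1) this applies at small scales around a regular point. The smoothness of the free boundary and of $w$ is then \cite[Theorem 1.1]{RR}.

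For the second claim we use the standard stratification that follows from the monotonicity formula \cite{Wei99,Whi97}. Outside a set of dimension $n-2$, some blow-up is invariant in $n-1$ directions. Such a blow-up is $(x\cdot\nu)_+$ or $|x\cdot\nu|$ with $|\nu|=1$.
\end{proof}

The following Liouville theorem is where we use $s\neq2$.

\begin{lemma}\label{lem Liouville}
Let $w$ be a Lipschitz solution in $\R^n$, and assume that for some $\sd\in\R$
\[
w=|x_n|-{\textstyle\frac12}\sd+o(1)\quad\textrm{as }|x_n|\to\infty,\textrm{ uniformly in }x'.
\]
Then $w=|x_n|$ and $\sd=0$ in each of the following cases:
\begin{enumerate}
\item $s<2$ and $\sd\leq0$;
\item $s>2$ and $\sd=0$;
\item $\Theta(y)\geq\Theta_2$ at some point $y$ with $w(y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem basic}(3) we have $w\geq|x_n|-\frac12\sd$. Let $u=c_\gamma w^\beta$ and $u_0=c_\gamma|x_n|^\beta$.

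(1) The function $\phi=u-u_0$ is $C^1$ and nonnegative. Since $\gamma<1$, it satisfies $-\Delta\phi=u_0^{\gamma-1}-u^{\gamma-1}\geq0$. If $\phi\not\equiv0$, then $\mu_R:=\inf_{B_R}\phi\in(0,\phi(0)]$. On $B_R\cap\{u_0\leq\mu_R\}$ we have $u\geq2u_0$, so $-\Delta\phi\geq c|x_n|^{\beta-2}$ there. For large $R$ this gives
\[
\int_{B_R}-\Delta\phi\geq cR^{n-1}\mu_R^{1-1/\beta}.
\]
The Green function of $B_{2R}$ is at least $cR^{2-n}$ on $B_R\times B_R$. Hence $\mu_R\geq cR\mu_R^{1-1/\beta}$, that is, $\mu_R\geq cR^\beta$. This is impossible for large $R$.

(2) Let $w_1(x_n)$ be the even solution with $w_1(0)=1$. It satisfies $(w_1')^2=1-w_1^{-s}$, so
\[
({\textstyle\frac12}w_1^2)''=1+({\textstyle\frac s2}-1)w_1^{-s}>1 .
\]
Integrating twice, $\liminf_{|x_n|\to\infty}(w_1-|x_n|)>0$. Thus, for each $t>0$, the solution $w_t=tw_1(x_n/t)$ is larger than $w$ outside a slab. Since $\gamma>1$, the function $(u-c_\gamma w_t^\beta)_+$ is subharmonic. It is bounded and vanishes outside the slab, so it is zero. Letting $t\to0$ gives $w\leq|x_n|$.

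(3) The blow-down of $w$ is $|x_n|$, so $\mathcal W\equiv\Theta_2$ at the center $y$. Then $w$ is homogeneous about $y$, and hence $w=|x_n-y_n|$. The asymptotics force $y_n=\sd=0$.
\end{proof}

\section{Analytic estimates for the hodograph equation}\label{sec3}

Where $w>0$ and $\partial_nw>0$, we define $v$ by the hodograph transform $w(x',z+v(x',z))=z$, as in \cite{KN77,CT25}. Equation \eqref{eq w} is the Euler--Lagrange equation of $\int w^s(1+|\nabla w|^2)$. Changing variables in this integral we find
\begin{equation}\label{eq v}
\dv\big(z^s\ba(\nabla v)\big)=0,\qquad \ba(p)=\Big(\frac{p'}{1+p_n},\ \frac12-\frac{1+|p'|^2}{2(1+p_n)^2}\Big).
\end{equation}
We have $\ba(p)=p+\bN(p)$, where $\bN$ is analytic near $0$ and $\bN(p)=O(|p|^2)$. We fix a small $\eta_0=\eta_0(n,s)$ and multiply $\bN$ by a cutoff which equals $1$ for $|p|\leq\eta_0$, so that
\[
|D\bN|\leq C\eta_0,\qquad|D^2\bN|\leq C\qquad\textrm{in }\R^n .
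\]
From now on \eqref{eq v} denotes the modified equation. As $\ba$ is strongly monotone, the Dirichlet problem in half balls is uniquely solvable and the weak comparison principle holds.

We need Schauder estimates with complex coefficients. For real coefficients they are proved in \cite{TTV}. The proof of our version is in Section \ref{sec7}.

\begin{lemma}\label{lem Schauder}
Let $\cA$ be a smooth field of complex symmetric matrices on $\overline{B_1^+}$. Assume that at each point some multiple $e^{i\theta}\cA$ has positive definite real part, and that $\cA e_n$ is parallel to $e_n$ on $\{z=0\}$. Let $V\in H^1_s(B_1^+)$ solve
\[
\dv(z^s\cA\nabla V)=\dv(z^s\bG)+z^sg .
\]
Then for $\rho<1$, with $C$ depending also on $\cA$ and $\rho$,
\[
\|\nabla V\|_{C^{1/2}(B_\rho^+)}\leq C\big(\|\nabla V\|_{L^2_s}+\|\bG\|_{C^{1/2}}+\|g\|_{L^\infty}\big).
\]
Moreover, $(\cA\nabla V-\bG)\cdot e_n=0$ on $\{z=0\}$.
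\end{lemma}

\begin{corollary}\label{cor interior}
Let $\rho<1$. Every weak solution $v$ of \eqref{eq v} in $B_1^+$ satisfies $\ba_n(\nabla v)=0$ on $\{z=0\}$ and
\[
\|\nabla v\|_{C^{1/2}(B_\rho^+)}\leq C_\rho\inf_{c\in\R}\|v-c\|_{L^2_s(B_1^+)} .
\]
If $v_1,v_2$ are two solutions with $\osc v_i\leq C$, then
\[
\|v_1-v_2\|_{C^{1,1/2}(B_\rho^+)}\leq C_\rho\|v_1-v_2\|_{L^2_s(B_1^+)}.
\]
\end{corollary}

\begin{proof}
By Caccioppoli's inequality it suffices to have $\|\nabla v\|_{L^2_s}$ and $\|\nabla(v_1-v_2)\|_{L^2_s}$ on the right. Let $[\![f]\!]$ be the supremum of
\[
t^{\frac{n+s}2}\big(\|f\|_{L^\infty}+t^{1/2}[f]_{C^{1/2}}\big)
\]
over the sets $B_t(x)\cap\{z>0\}$ with $B_{4t}(x)\subset B_1$. By scaling and covering, Lemma \ref{lem Schauder} with $\cA=I$ and $g=0$ gives $[\![\nabla V]\!]\leq C\|\nabla V\|_{L^2_s}+C[\![\bG]\!]$.

Let $v^0=0$, and let $v^{j+1}$ solve $\dv(z^s(\nabla v^{j+1}+\bN(\nabla v^j)))=0$ with the boundary values of $v$. For $\eta_0$ small, $v^j\to v$ in $H^1_s$, and
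\[
[\![\nabla v^{j+1}]\!]\leq C\|\nabla v\|_{L^2_s}+C\eta_0[\![\nabla v^j]\!].
\]
This proves the first estimate, and the condition on $\{z=0\}$ follows from the lemma.

The difference $\phi=v_1-v_2$ solves $\dv(z^s(\nabla\phi+\mathcal B\nabla\phi))=0$, where $|\mathcal B|\leq C\eta_0$ and $\mathcal B$ is locally bounded in $C^{1/2}$. On balls of radius $t$ with $t^{1/2}[\mathcal B]_{C^{1/2}}\leq\eta_0$, the same argument applies to $\phi$.
\end{proof}

Let $f$ be real analytic in a ball centered at $y'\in\R^{n-1}$. We set
\[
\|f\|^*_\rho=\sup_{|\omega|=1}\ \sup_{\zeta\in\C,\ |\zeta|\leq\rho}|f(y'+\zeta\omega)|,
\]
where $\zeta\mapsto f(y'+\zeta\omega)$ denotes the holomorphic extension from the real segment, and $\|f\|_\rho^*=\infty$ if there is none. The point of the next result is that $\kappa$ may be arbitrarily close to $1$.

\begin{proposition}\label{prop analytic}
Given $\kappa\in(1,2]$, there are $\e_1,C>0$ such that the following holds. Let $v_1,v_2$ solve \eqref{eq v} in $B_1^+$, with $|v_i-c|\leq\e_1$ for some $c\in\R$. Then the traces $v_i(\cdot,0)$ are real analytic in $B'_{1/\kappa}$, and
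\[
\|v_1(\cdot,0)-v_2(\cdot,0)\|^*_{1/\kappa}\leq C\|v_1-v_2\|_{L^2_s(B_1^+)} .
\]
\end{proposition}

\begin{proof}
We may assume $c=0$. Fix $1/\kappa<r_1<r_2<r_3<1$ and radial cutoffs $\chi,\xi$, with $\chi=1$ on $B_{r_1}$, $\chi\in C_c^\infty(B_{r_2})$, $\xi=1$ on $B_{r_2}$ and $\xi\in C_c^\infty(B_{r_3})$. Let $X$ be the Banach space of complex functions $V\in H^1_s(B_1^+)$ which vanish on the curved boundary and have $\nabla V\in C^{1/2}(\overline{B_{r_3}^+})$.

\medskip\noindent\emph{Step 1: The deformed equation.} Let $v$ be $v_1$ or $v_2$. Then $V=\xi v$ solves
\[
\dv\big(z^s(\nabla V+\xi\bN(\nabla V))\big)=\dv(z^s\bG)+z^sg,
\]
where $\bG=\nabla V+\xi\bN(\nabla V)-\xi\ba(\nabla v)$ and $g=\nabla\xi\cdot\ba(\nabla v)$ vanish in $B_{r_2}$ and outside $B_{r_3}$. By Corollary \ref{cor interior}, the pair $(\bG,g)$ has $C^{1/2}$ norm at most $C\e_1$. The difference of the pairs associated to $v_1$ and $v_2$ has norm at most $C\|v_1-v_2\|_{L^2_s}$.

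For $\lambda\in\C$ and $b\in\C^{n-1}$ let
\[
\Phi(x)=e^{\lambda\chi(x)}x+\chi(x)(b,0),\qquad \mathcal J=e^{s\lambda\chi}\det D\Phi,\qquad\cA=\mathcal J\,D\Phi^{-1}D\Phi^{-T}.
\]
If $\lambda,b$ are real and small, $\Phi$ is a diffeomorphism of $B_1^+$ which is the identity outside $B_{r_2}$. Then $U=V\circ\Phi$ solves
\begin{equation}\label{eq deformed}
\dv\Big(z^s\big(\cA\nabla U+\xi\mathcal J\,D\Phi^{-1}\bN(D\Phi^{-T}\nabla U)\big)\Big)=\dv(z^s\bG)+z^sg .
\end{equation}
We now solve \eqref{eq deformed} for complex parameters, using the holomorphic extension of $\bN$ near $0$.

\medskip\noindent\emph{Step 2: The linear part is invertible for $\lambda\in i\R$ and $b=0$.} Write
\[
r=|x|=e^t,\qquad R=re^{\lambda\chi},\qquad\vartheta=1+\lambda r\chi'(r),\qquad a=\frac{n+s-2}2>0 .
\]
Notice that ${\rm Re}\,\vartheta=1$. If $\Pi$ is the projection onto the radial direction, then
\[
\cA=e^{2a\lambda\chi}\big(\vartheta^{-1}\Pi+\vartheta(I-\Pi)\big),
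\]
which satisfies the hypotheses of Lemma \ref{lem Schauder}.

Given $U$, let $\psi=R^aU$ and $\varphi=R^{-a}\overline\psi$. The map $U\mapsto\varphi$ is a conjugate-linear isomorphism of the space of test functions. In polar coordinates $(t,\omega)$ we have $R^aU_t=\psi_t-a\vartheta\psi$ and $R^a\varphi_t=\overline\psi_t-a\vartheta\overline\psi$. Therefore
\[
\int z^s\cA\nabla U\cdot\nabla\varphi=\iint\Big(\vartheta^{-1}|\psi_t|^2-a\,\partial_t|\psi|^2+\vartheta\big(a^2|\psi|^2+|\nabla_\omega\psi|^2\big)\Big)\,\omega_n^s\,d\omega\,dt .
\]
The second term integrates to zero, and the real part of the rest is at least $c\int z^s|\nabla U|^2$. By the Lax--Milgram theorem and Lemma \ref{lem Schauder}, the linear equation $\dv(z^s\cA\nabla U)=\dv(z^s\bG)+z^sg$ has a bounded solution operator, from $C^{1/2}$ data supported in the support of $\xi$ into $X$.

\medskip\noindent\emph{Step 3: Holomorphic dependence.} By a Neumann series and the compactness of $i[-4,4]$, the solution operator is uniformly bounded and holomorphic in
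\[
\mathcal U=\{(\lambda,b):|{\rm Re}\,\lambda|<t_0,\ |{\rm Im}\,\lambda|<4,\ |b|<t_0\}
\]
for some $t_0>0$. The nonlinear term in \eqref{eq deformed} is holomorphic and quadratically small in $X$. If $\e_1$ is small, the contraction principle gives a unique small solution $U_{\lambda,b}\in X$. It is holomorphic in $(\lambda,b)\in\mathcal U$ and uniformly Lipschitz with respect to $(\bG,g)$. For small real parameters, uniqueness gives $U_{\lambda,b}=V\circ\Phi$.

In particular $v(x'+b,0)=U_{0,b}(x',0)$ for $|x'|<r_1$ and small real $b$, so the trace of $v$ is real analytic.

Fix a unit vector $\omega\in\R^{n-1}$, and let $f(\lambda,\rho)=U_{\lambda,0}(\rho\omega,0)$ for $0<\rho<r_1$. For small real $\lambda$ we have $f=v(e^\lambda\rho\omega,0)$, so $\partial_\lambda f=\rho\,\partial_\rho f$. This identity extends to all $\lambda$ by holomorphy. Thus $F(\rho e^{i\theta})=f(i\theta,\rho)$, $|\theta|<4$, satisfies the Cauchy--Riemann equations. For small $\rho$ it agrees with the Taylor series of $v(\zeta\omega,0)$ at $\zeta=0$. Hence $F$ is single-valued and holomorphic in $\{|\zeta|<r_1\}$. The estimate follows from the Lipschitz dependence on $(\bG,g)$.
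\end{proof}

\section{Approximation by solutions without necks}\label{sec4}

In this section $w$ is an $L$-Lipschitz solution with
\begin{equation}\label{eq flat}
\big|w-|x_n|\big|\leq\e_0\quad\textrm{in }B_{10},
\end{equation}
where $\e_0$ is small. We fix $\eta=\eta(n,s)$ much smaller than $\eta_0$.

Given $x'\in B_3'$, let $\{x'\}\times(a^+,5]$ and $\{x'\}\times[-5,a^-)$ be the maximal segments on which, with the corresponding sign,
\begin{equation}\label{eq good}
w>0\qquad\textrm{and}\qquad|\nabla w\mp e_n|+w|D^2w|<\eta .
\end{equation}
Clearly $a^-\leq a^+$. We define
\[
\varrho^\pm(x')=w(x',a^\pm),\qquad\varrho=\max\{\varrho^+,\varrho^-\},\qquad m=\varrho^++\varrho^-+(a^+-a^-),
\]
and for a ball $B\subset B_3'$,
\[
\ell(B)=\sup_B\varrho,\qquad\delta(B)=\sup_Bm\geq\ell(B).
\]
By interior estimates, \eqref{eq good} holds where $|x_n|\geq C\e_0$. Hence $\delta(B_3')\leq C\e_0$.

On the two segments we define $v^\pm$ by $w\big(x',\pm(z+v^\pm(x',z))\big)=z$. In the open set $\{\varrho^\pm(x')<z<4\}$, the function $v^\pm$ is smooth, solves \eqref{eq v}, and satisfies
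\begin{equation}\label{eq sheets}
|v^\pm|\leq C\e_0,\qquad|\nabla v^\pm|+z|D^2v^\pm|\leq C\eta .
\end{equation}

\subsection{The approximation}

The next lemma is where we use $s>1$.

\begin{lemma}\label{lem approx}
Let $B\subset B_3'$ be a ball of radius at most $1$. There are solutions $v_B^\pm$ of \eqref{eq v} in $B^+$ such that, for every $\ell\in[\ell(B),1]$,
\begin{equation}\label{eq approx}
\big|v^\pm_B(x',z)-v^\pm(x',\max\{z,3\ell\})\big|\leq C\ell\min\{1,(\ell/z)^\sigma\}\quad\textrm{in }B^+ .
\end{equation}
\end{lemma}

\begin{proof}
We drop the sign. By \eqref{eq sheets} it suffices to take $\ell=\ell(B)$. If $\ell=0$, then $v$ is a Lipschitz solution in $B^+$, hence a weak solution, and we take $v_B=v$.

If $\ell>0$, let $\bar v(x',z)=v(x',\ell h(z/\ell))$, where $h$ is smooth and nondecreasing, $h=2$ on $[0,1]$, and $h(t)=t$ for $t\geq3$. Then $|\nabla\bar v|+z|D^2\bar v|\leq C\eta$. Let $v_B$ solve \eqref{eq v} in $B^+$ with the boundary values of $\bar v$.

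Define $\psi(z)$ by $\psi(\infty)=0$ and $\psi'=-\min\{1,(3\ell/z)^{1+\sigma}\}$. Then
\[
0\leq\psi\leq C\ell\min\{1,(\ell/z)^\sigma\},\qquad0\leq\psi''\leq(1+\sigma)|\psi'|/z .
\]
Let $\mathcal M(v)=D\ba(\nabla v):D^2v+\frac sz\ba_n(\nabla v)$ be the operator in \eqref{eq v}, divided by $z^s$. Since $\mathcal M(\bar v)=0$ for $z>3\ell$, we have $|\mathcal M(\bar v)|\leq C\eta|\psi'|/z$ everywhere. Therefore
\[
\mathcal M(\bar v+\psi)\leq\frac{|\psi'|}z\big(1+\sigma-s+C\eta_0+C\eta\big)<0 ,
\]
and in the same way $\mathcal M(\bar v-\psi)>0$. The Lipschitz functions $\bar v\pm\psi$ are thus a weak supersolution and a weak subsolution. By comparison, $|v_B-\bar v|\leq\psi$.
\end{proof}

We define the separation of the two approximate sheets by
\[
d_B(x')=v_B^+(x',0)+v_B^-(x',0).
\]
From \eqref{eq approx} and \eqref{eq sheets} we get
\begin{equation}\label{eq dm}
|d_B-m|\leq C\ell(B)\quad\textrm{in }B,\qquad\textrm{and hence}\qquad\sup_B|d_B|\leq C\delta(B).
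\end{equation}
Next, let $\tilde B\subset B$ be a ball of radius $\tilde r\geq\ell:=\ell(B)$. By \eqref{eq approx},
\begin{equation}\label{eq nested 0}
|v^\pm_B-v^\pm_{\tilde B}|\leq C\ell\min\{1,(\ell/z)^\sigma\}\quad\textrm{in }\tilde B^+ .
\end{equation}
The quadratic mean of the right-hand side over $\tilde B^+$, with weight $z^s$, is at most $C\ell(\ell/\tilde r)^\sigma$. So Corollary \ref{cor interior} gives, for $t<1$,
\begin{equation}\label{eq nested}
|v^\pm_B-v^\pm_{\tilde B}|+\tilde r\,|\nabla(v^\pm_B-v^\pm_{\tilde B})|\leq C_t\,\ell\,(\ell/\tilde r)^\sigma\quad\textrm{in }(t\tilde B)^+ .
\end{equation}

\subsection{The size of the necks}

We now blow up at the scale of the necks.

\begin{lemma}\label{lem blowup}
Let $w_k$ satisfy \eqref{eq flat}. Let $B_k\subset B_3'$ be balls of radius $r_k\leq1$, let $y_k'\in\frac12B_k$, and let $\ell_k\geq\ell(B_k)$ be positive. Assume that
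\[
\ell_k=o(r_k),\qquad\osc v^\pm_{B_k}=o(r_k),\qquad d_{B_k}(y_k')/\ell_k\to\sd\in\R .
\]
\begin{enumerate}
\item If $\sd=0$, then $\varrho(y_k')<\ell_k/2$ for large $k$.
\item If $s<2$, then $\sd\geq0$.
\item If each $y_k'$ is the projection of a two-plane point of $w_k$ in $B_1$, then $\sd=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b_k=\frac12(v_{B_k}^+-v_{B_k}^-)(y_k',0)$ and $\tilde w_k(x)=w_k((y_k',b_k)+\ell_kx)/\ell_k$. By Corollary \ref{cor interior}, $\nabla v^\pm_{B_k}\to0$ uniformly in $(\frac34B_k)^+$. Hence, by \eqref{eq approx}, for $z\geq3$ the level set $\{\tilde w_k=z\}$ contains two graphs
\[
x_n=\pm\big(z+{\textstyle\frac12}\sd+O(z^{-\sigma})+o(1)\big),
\]
where $o(1)\to0$ locally uniformly in $(x',z)$. A subsequence therefore converges to a Lipschitz solution $w_\infty$ in $\R^n$ with
\[
w_\infty=|x_n|-{\textstyle\frac12}\sd+O(|x_n|^{-\sigma}).
\]
Claim (2) follows from Lemma \ref{lem Liouville}(1). In (3), the rescaled two-plane points lie between the two graphs, so they converge along a subsequence. By monotonicity the limit point has density at least $\Theta_2$, and Lemma \ref{lem Liouville}(3) applies.

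If $\sd=0$, then $w_\infty=|x_n|$. Suppose that, say, $\varrho^+(y_k')\geq\ell_k/2$ along a subsequence. Condition \eqref{eq good} is scale invariant and fails at $(y_k',a^+)$. After rescaling, these points converge to a point $te_n$ with $t\in[\frac12,1]$. But $\tilde w_k\to x_n$ in $C^2$ near that point, a contradiction.
\end{proof}

We say that $B=B'_r(y')$, with $|y'|\leq1$ and $r\leq1$, is \emph{admissible} if
\[
\delta(B'_t(y'))\leq\e_0^{1/2}\,t^{5/4}\qquad\textrm{for all }t\in[r,1].
\]

\begin{proposition}\label{prop key}
Let $\kappa\in(1,2]$ and $\sigma_1=\sigma/10$. If $\e_0$ is small, depending on $\kappa$, then every admissible ball $B$ of radius $r$ satisfies
\begin{gather}
\|d_B\|^*_{r/\kappa}\leq1,\qquad\|d_B-d_{\kappa^{-1}B}\|^*_{r/\kappa^2}\leq\delta(B)^{1+\sigma_1},\label{eq key a}\\
\delta(\kappa^{-4}B)\leq C\sup_{\kappa^{-2}B}|d_B|+\delta(B)^{1+\sigma_1}.\label{eq key b}
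\end{gather}
\end{proposition}

\begin{proof}
Write $\ell=\ell(B)$ and $\delta=\delta(B)$. Admissibility gives $\delta/r\leq\e_0^{2/5}\delta^{1/5}$. So for any given constant $C$, if $\e_0$ is small,
\begin{equation}\label{eq absorb}
C\ell(\ell/r)^{\sigma/2}\leq\delta^{1+\sigma_1}.
\end{equation}

\medskip\noindent\emph{Step 1: We have $\osc v_B^\pm\leq C\e_0^{1/2}r$.} For balls of radius at least $\frac14$, \eqref{eq sheets} and \eqref{eq approx} give $|v_B^\pm|\leq C\e_0$. For smaller $r$ we apply \eqref{eq nested} to the pairs $2^iB\subset2^{i+1}B$, $i\geq1$, up to a ball of radius between $\frac12$ and $1$. By admissibility, the gradient changes by at most $C\e_0^{1/2}(2^ir)^{1/4}$ at each step. Summing, $|\nabla v^\pm_{2B}|\leq C\e_0^{1/2}$ in $B^+$. The claim then follows from \eqref{eq nested 0}.

\medskip\noindent\emph{Step 2: Proof of \eqref{eq key a}.} By Step 1 we can apply Proposition \ref{prop analytic}, rescaled, to $v_B^\pm$ and a constant. Together with \eqref{eq dm} this gives the first bound. Applying it in $(\kappa^{-1}B)^+$ to $v^\pm_B$ and $v^\pm_{\kappa^{-1}B}$, and using \eqref{eq nested 0} and \eqref{eq absorb}, we get the second.

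\medskip\noindent\emph{Step 3: We claim that}
\begin{equation}\label{eq necks}
\ell^*:=\ell(\kappa^{-3}B)\leq C\Big(\sup_{\kappa^{-2}B}|d_B|+\ell(\ell/r)^{\sigma/2}\Big).
\end{equation}
If not, there is a sequence of examples with $\e_0\to0$ in which $\ell^*>0$ and the bracket is $o(\ell^*)$. In particular $\ell/r\to0$ and $\ell^*\geq\ell^2/r$.

Let $t=r(\ell/r)^{1/4}$. We start from a point of $\kappa^{-3}B$ where $\varrho\geq\ell^*/2$. Whenever there is a point within distance $t$ at which $\varrho$ is more than twice as large, we move to it. Since $\varrho\leq\ell$ in $B$, there are at most $C\log(r/\ell)$ moves, and the total displacement is $o(r)$. We end at a point $y'$ such that
\[
\tilde B:=B'_t(y')\subset\kappa^{-2}B,\qquad\ell(\tilde B)\leq2\varrho(y'),\qquad\varrho(y')\geq\ell^*/2 .
\]
By Step 1 and Corollary \ref{cor interior}, $\nabla v_B^\pm\to0$ uniformly in $\tilde B^+$. So \eqref{eq nested 0} gives $\osc v^\pm_{\tilde B}=o(t)$. By \eqref{eq nested},
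\[
|d_{\tilde B}(y')|\leq|d_B(y')|+C\ell(\ell/r)^{3\sigma/4}=o(\varrho(y')).
\]
This contradicts Lemma \ref{lem blowup}(1), applied in $\tilde B$ with $\ell_k=2\varrho(y')$.

\medskip\noindent\emph{Step 4: Proof of \eqref{eq key b}.} By \eqref{eq dm} and \eqref{eq nested}, in $\kappa^{-4}B$ we have
\[
m\leq|d_{\kappa^{-3}B}|+C\ell^*\leq|d_B|+C\ell(\ell/r)^\sigma+C\ell^* .
\]
We conclude by \eqref{eq necks} and \eqref{eq absorb}.
\end{proof}

\section{Unique continuation at two-plane points}\label{sec5}

\subsection{Decay of the flatness}

\begin{proposition}\label{prop decay}
If $0$ is a two-plane point, then \eqref{eq decay intro} holds after a rotation.
\end{proposition}

\begin{proof}
It suffices to prove the following improvement of flatness, and iterate it. There is $\theta>0$ such that if \eqref{eq flat} holds with $\e_0=\e$ small, then for some unit vector $\nu$
\begin{equation}\label{eq improve}
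\big|w-|x\cdot\nu|\big|\leq\theta^{5/4}\e\quad\textrm{in }B_{10\theta}.
\end{equation}
We argue by compactness, along a sequence with $\e\to0$. Let $B=B_1'$. By Corollary \ref{cor interior}, along a subsequence $v_B^\pm/\e\to v_\infty^\pm$ in $C^1(\overline{B^+_{1/2}})$. The limits are bounded in $C^{1,1/2}$ and satisfy $\partial_zv_\infty^\pm=0$ on $\{z=0\}$. Let $d_\infty=(v_\infty^++v_\infty^-)(\cdot,0)$. Lemma \ref{lem blowup}(3), with $\ell_k=C\e$, gives $d_\infty(0)=0$.

\medskip\noindent\emph{Step 1: We have $\nabla d_\infty(0)=0$.} If $s<2$ this is clear, since $d_\infty\geq0$ by Lemma \ref{lem blowup}(2).

Let $s>2$, and suppose that $\nabla d_\infty(0)\neq0$. We adapt the directional monotonicity argument from the obstacle problem \cite[Chapter 4]{PSU12}. Let $e'$ be the unit vector in the direction of $\nabla d_\infty(0)$. Choose $t\in\R$ so that the two numbers $e'\cdot\nabla v_\infty^\pm(0)\pm t$ are equal. They are then positive. For $e=(-e',\e t)$ we have, on the two sheets,
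\[
\partial_ew=\frac{e'\cdot\nabla_{x'}v^\pm\pm\e t}{1+\partial_zv^\pm}.
\]
By \eqref{eq approx} and interior estimates, $|\nabla v^\pm-\nabla v_B^\pm|\leq C(\e/z)^{1+\sigma}$ for $z\geq C\e$. Hence there are $c,r_0>0$, independent of $\e$, such that
\begin{equation}\label{eq direction}
\partial_ew\geq c\e-C(\e/w)^{1+\sigma}\quad\textrm{in }B_{r_0}\cap\{w>0\}.
\end{equation}
Where $w\leq C\e$ this follows from the Lipschitz bound. After reducing $c$, \eqref{eq direction} holds for an open set of vectors $e$.

Let $u=c_\gamma w^\beta$ and $\phi=\big(u-\frac1{c\e}\partial_eu\big)_+$. Since $\beta-1\geq1+\sigma$ and $w\leq1$, \eqref{eq direction} gives $\phi\leq C\e^\sigma$ in $B_{r_0}$. In $\{\phi>0\}$ we have $u>0$. There, with $q=\gamma-1\in(0,1)$, the weighted arithmetic-geometric mean inequality gives
\[
\Delta\phi=q\,u^{q-1}\phi+(1-q)u^q\geq\phi^q .
\]
If $\phi(x_0)>0$ at some $x_0\in B_{r_0/2}$, comparison with the radial solution $c|x-x_0|^\beta$ yields $\sup_{B_{r_0}}\phi\geq cr_0^\beta$. This is false for small $\e$. Thus $\partial_eu\geq0$ in $B_{r_0/2}$ for an open set of vectors $e$. This is incompatible with a blow-up of the form $|x\cdot\nu|$ at $0$.

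\medskip\noindent\emph{Step 2: Conclusion.} Fix $\theta$ small, and let $\ell'=C_1\theta^{3/2}\e$ with $C_1$ a large constant independent of $\theta$. By Step 1 there are $b\in\R$ and $\xi\in\R^{n-1}$, both of size $O(\e)$, such that for small $\e$
\[
\big|v_B^\pm\mp(b+\xi\cdot x')\big|\leq\ell'\quad\textrm{in }B^+_{800\theta}.
\]
By \eqref{eq nested}, the approximations in $B'_{640\theta}$ and $B'_{40\theta}$ differ from $v_B^\pm$ by $o(\e)$ in the concentric half balls of half the radius. For small $\e$ the ball $B'_{640\theta}$ is admissible, and \eqref{eq key b} with $\kappa=2$ gives $\delta(B'_{40\theta})\leq C\ell'$. Now \eqref{eq approx} in $B'_{40\theta}$ shows that
\[
\big|v^\pm\mp(b+\xi\cdot x')\big|\leq C\ell'\quad\textrm{in }B^+_{20\theta}\cap\{z\geq C\ell'\}.
\]
Since $w$ is Lipschitz, it follows that $\big|w-|x_n-b-\xi\cdot x'|\big|\leq C\ell'$ in $B_{10\theta}$. As $w(0)=0$, we have $|b|\leq C\ell'$. Normalizing the vector $(-\xi,1)$ costs $O(\e^2)$. This proves \eqref{eq improve} when $\theta$ is small.
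\end{proof}

After a rescaling we may therefore assume that \eqref{eq flat} holds, with $\e_0$ as small as we wish, and that $\big|w-|x_n|\big|\leq\e_0|x|^{5/4}$ in $B_{10}$. By interior estimates,
\begin{equation}\label{eq origin}
\delta(B'_t)\leq C\e_0\,t^{5/4}\qquad\textrm{for }0<t\leq3 .
\end{equation}
In particular, all the balls $B_t'$ with $t\leq1$ are admissible.

\subsection{A three-ball inequality}

Given $B=B_r'(y')$ and $\kappa$, we write
\[
\rho_j=\kappa^{-j}r,\qquad\delta_j=\delta(\kappa^{-j}B),\qquad d_j=d_{\kappa^{-j}B},\qquad\lambda=1+{\textstyle\frac12}\sigma_1 .
\]
The next lemma plays the role of a Carleman estimate. It improves a rate of decay by the factor $\lambda$, at the cost of five steps in $j$.

\begin{lemma}\label{lem step}
There are an absolute constant $C_0$, and $\tau_0$ depending on $\kappa$, such that the following holds for $\e_0$ as in Proposition \ref{prop key}. Let $\kappa^J\geq2$, and let $\kappa^{-J}B$ be admissible. Assume that for some $\tau\geq\tau_0$ and some integer $i_0\geq0$,
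\[
\delta_j\leq e^{-\tau(j-i_0)}\quad\textrm{for }0\leq j\leq J,\qquad\textrm{and}\qquad\delta_J\leq e^{-C_0\tau J}.
\]
Then $\delta_j\leq e^{-\lambda\tau(j-i_0-5)}$ for $0\leq j\leq J$.
\end{lemma}

\begin{proof}
Fix a unit vector $\omega$ and expand $d_j(y'+\zeta\omega)=\sum_ka_{j,k}\zeta^k$. By \eqref{eq key a} and Cauchy's estimates,
\begin{equation}\label{eq Cauchy}
|a_{j,k}|\leq\rho_{j+1}^{-k},\qquad|a_{j,k}-a_{j+1,k}|\leq\delta_j^{1+\sigma_1}\rho_{j+2}^{-k}.
\end{equation}
The function $\zeta\mapsto d_J(y'+\zeta\omega)$ is bounded by $1$ on the disc of radius $\rho_{J+1}$. By \eqref{eq dm} it is bounded by $C\delta_J$ on the real diameter. By the two-constants theorem, it is at most $(C\delta_J)^{c_0}$ on the disc of half the radius, where $c_0>0$ is an absolute constant. Hence
\begin{equation}\label{eq inner}
|a_{J,k}|\leq C\delta_J^{c_0}(2/\rho_{J+1})^k .
\end{equation}

Let $i_0\leq j\leq J$, and define $k_0$ by $\kappa^{k_0}=e^{\lambda\tau}$. For $k\geq k_0$ we telescope from the index $i_0$ and get
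\[
\sum_{k\geq k_0}|a_{j,k}|\rho_{j+2}^k\leq Ce^{-\lambda\tau(j-i_0)}+C\sum_{i_0\leq i<j}\delta_i^{1+\sigma_1}e^{\lambda\tau(i-j)} .
\]
For $k<k_0$ we telescope from the index $J$. Using $(2\kappa^J)^{k_0}\leq e^{2\lambda\tau J}$, we get
\[
\sum_{k<k_0}|a_{j,k}|\rho_{j+2}^k\leq C\tau\,\delta_J^{c_0}e^{2\lambda\tau J}+C\tau\sum_{j\leq i<J}\delta_i^{1+\sigma_1}e^{\lambda\tau(i-j)} .
\]
By assumption,
\[
\delta_i^{1+\sigma_1}e^{\lambda\tau(i-j)}\leq e^{-\lambda\tau(j-i_0)}e^{-\sigma_1\tau(i-i_0)/2}.
\]
Moreover, with $C_0=6/c_0$ we have $\delta_J^{c_0}e^{2\lambda\tau J}\leq e^{-\lambda\tau J}$. Altogether, $|d_j|\leq C\tau e^{-\lambda\tau(j-i_0)}$ in $\kappa^{-j-2}B$. Then \eqref{eq key b} gives, for $\tau_0$ large,
\[
\delta_{j+4}\leq C\tau e^{-\lambda\tau(j-i_0)}\leq e^{-\lambda\tau(j-i_0-1)} .
\]
This is the claim for indices at least $i_0+4$. For smaller indices the claim is trivial.
\end{proof}

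We set
\[
\Lambda(x')=-\log m(x')\in(0,\infty],\qquad\Lambda(B)=\inf_B\Lambda=-\log\delta(B).
\]

\begin{corollary}\label{cor three}
Let $N\geq1$ be an integer, $\kappa=2^{1/(10N)}$, and let $\e_0$ be small depending on $N$. If $\frac18B$ is admissible and $B$ has radius at most $1$, then
\[
\Lambda({\textstyle\frac12}B)\geq\min\Big\{c_*\Lambda({\textstyle\frac18}B),\ {\textstyle\frac16}\lambda^N\Lambda(B)\Big\},\qquad c_*=\frac1{6C_0}.
\]
\end{corollary}

\begin{proof}
We may assume $\Lambda(B)<\infty$. Let $J=30N$, so that $\kappa^{-J}B=\frac18B$ and $\kappa^{-10N}B=\frac12B$. The first hypothesis of Lemma \ref{lem step} holds with $i_0=0$ and $\tau=\Lambda(B)/J$, and $\tau\geq\tau_0$ if $\e_0$ is small. We apply the lemma repeatedly, at most $N$ times, as long as $C_0\tau J\leq\Lambda(\frac18B)$.

When we stop we have $i_0\leq5N$, and so $\Lambda(\frac12B)\geq5N\tau=\tau J/6$. At that moment either $\tau J=\lambda^N\Lambda(B)$, or $\tau J>\Lambda(\frac18B)/C_0$.
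\end{proof}

We now fix the constants. Choose $A\geq1$ with $c_*e^{A/10}\geq2$, and let $p=100A$. Then choose $N$ such that
\begin{equation}\label{eq constants}
\lambda^N\geq12e^{2A},\qquad\lambda^{2N}>2^p .
\end{equation}
This determines $\kappa$, and then $\e_0$. The order of these choices is possible because $c_*$ and $\lambda$ do not depend on $\kappa$.

\subsection{Vanishing of infinite order}

\begin{proposition}\label{prop infinite}
If $\delta(B'_\rho)=O(\rho^k)$ as $\rho\to0$ for every $k$, then $m\equiv0$ near $0$.
\end{proposition}

\begin{proof}
\emph{Step 1: We have $|x'|^p\Lambda(x')\to\infty$ as $x'\to0$.} Take $B=B'_r$ with $r$ so small that $\delta_j\leq e^{-\tau_0j}$ for all $j\geq0$. For each $\tau$, the bound $\delta_J\leq e^{-C_0\tau J}$ holds for all large $J$. So Lemma \ref{lem step} can be applied any number of times, and it gives
\[
\delta_j\leq\exp\big(-\lambda^i\tau_0(j-5i)\big)\qquad\textrm{for all }i,j\geq0 .
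\]
Thus $\Lambda\geq\lambda^i\tau_0$ in the ball of radius $\rho_{5i+1}=\rho_1\,2^{-i/(2N)}$. The claim follows from \eqref{eq constants}.

\medskip\noindent\emph{Step 2: A family of barriers.} By Step 1 we can fix a small $R>0$ such that
\begin{equation}\label{eq start}
\Lambda(x')\geq2^{p+1}|x'|^{-p}\quad\textrm{in }B_R' .
\end{equation}
Let $\mu\in(0,R/4)$. For $a\in[0,R/2]$ and $t\in(0,R]$ we define
\[
D_a(t)=\min\big\{t,\max\{t-a,\mu\}\big\},\qquad\Psi_a(t)=R^{-p}\exp\int_t^R\frac{p}{D_a}.
\]
The function $D_a$ is nondecreasing and $1$-Lipschitz, and $D_a(R)\geq R/2$. Hence
\begin{equation}\label{eq Psi lower}
\Psi_a\geq(2D_a)^{-p}.
\end{equation}
Also $\Psi_0(t)=t^{-p}$. Since $D_a(t)$ does not depend on $a$ for $t\leq\mu$, we have $\Psi_{a'}\leq2\Psi_a$ whenever $|a-a'|\leq\mu^2/(2pR)$.

We claim that, regarding $\Psi_a$ as a function of $|x'|$,
\begin{equation}\label{eq self}
\Lambda\geq\Psi_a\quad\textrm{in }B_R'\qquad\Longrightarrow\qquad\Lambda\geq2\Psi_a\quad\textrm{in }B_R' .
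\end{equation}
Assume this for the moment. Starting from $a=0$, we reach $a=R/2$ in finitely many steps. Since $D_{R/2}\leq\mu$ on $(0,R/2]$, \eqref{eq Psi lower} gives $\Lambda\geq(2\mu)^{-p}$ in $B'_{R/2}$. Letting $\mu\to0$ we find $m\equiv0$ in $B'_{R/2}$.

\medskip\noindent\emph{Step 3: Proof of \eqref{eq self}.} At the origin $\Lambda=\infty$. For $|x'|\geq\frac34R$ we have $\Psi_a\leq(2/R)^p$, and \eqref{eq start} suffices. So let $0<t=|x'|<\frac34R$, and set
\[
D=D_a(t),\qquad r=\frac D{100},\qquad y'=\Big(1-\frac r{3t}\Big)x',\qquad B=B_r'(y').
\]
Then $x'\in\frac12B$. Points of $\frac18B$ have modulus at most $t-\frac5{24}r$, and points of $B$ have modulus at most $t+r$. On $[t-r,t+r]$ we have $D/2\leq D_a\leq2D$, and $pr=AD$. Therefore
\begin{equation}\label{eq two bounds}
\Lambda({\textstyle\frac18}B)\geq e^{A/10}\Psi_a(t),\qquad\Lambda(B)\geq e^{-2A}\Psi_a(t).
\end{equation}

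Let us check that $\frac18B$ is admissible. If $r/8\leq\rho\leq R/8$, then $B'_\rho(y')\subset B_R'$, and $D_a\leq1000\rho$ on this ball. By \eqref{eq Psi lower},
\[
\delta(B'_\rho(y'))\leq\exp\big(-(2000\rho)^{-p}\big)\leq\e_0^{1/2}\rho^{5/4},
\]
provided that $R$ was chosen small enough, independently of $\mu$ and $a$. If $R/8\leq\rho\leq1$, then $B'_\rho(y')\subset B'_{7\rho}\cap B_3'$, and we use \eqref{eq origin}.

Now Corollary \ref{cor three}, \eqref{eq two bounds} and \eqref{eq constants} give
\[
\Lambda(x')\geq\min\big\{c_*e^{A/10},\ {\textstyle\frac16}\lambda^Ne^{-2A}\big\}\Psi_a(t)\geq2\Psi_a(t). \qedhere
\]
\end{proof}

\subsection{Vanishing of finite order}

\begin{proof}[Proof of Theorem \ref{thm 2}]
Estimate \eqref{eq decay intro} is Proposition \ref{prop decay}. Let
\[
k^*=\sup\big\{k:\delta(B'_\rho)=O(\rho^k)\textrm{ as }\rho\to0\big\}\in[{\textstyle\frac54},\infty].
\]

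If $k^*=\infty$, then $m\equiv0$ in a small admissible ball $B$ centered at $0$. So $a^+=a^-$ in $B$, and near $0$ the set $\{w=0\}$ is the graph of $a^+=v_B^+(\cdot,0)$. This function is real analytic near $0$, by Step 1 in the proof of Proposition \ref{prop key} and Proposition \ref{prop analytic}. Thus (i) holds.

Suppose that $k^*<\infty$. Take $B=B_1'$, and a non-integer $k'$ with $k^*<k'<(1+\sigma_1)k^*$. Then $\delta_j^{1+\sigma_1}\leq C\rho_j^{k'}$, where constants may now depend on $w$. Let $P_{j,k}$ be the homogeneous part of degree $k$ in the Taylor series of $d_j$ at $0$. We use \eqref{eq Cauchy}. For $k<k'$, the polynomials $P_{j,k}$ converge as $j\to\infty$ to a limit $P_k$, with an error $O(\rho_j^{k'-k})$. For $k>k'$, telescoping from the index $0$ gives $\sum_{k>k'}|P_{j,k}|\leq C\rho_j^{k'}$ in $B'_{\rho_{j+2}}$. Hence
\begin{equation}\label{eq expansion}
d_j=\sum_{k<k'}P_k+O(\rho_j^{k'})\quad\textrm{in }B'_{\rho_{j+2}} .
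\end{equation}
If all the $P_k$ were zero, \eqref{eq key b} would give $\delta_j=O(\rho_j^{k'})$, against the definition of $k^*$. Let $P=P_k$ be the first nonzero one. By \eqref{eq dm} and \eqref{eq key b}, $\delta_j$ is comparable to $\rho_j^k$ for large $j$. So $k=k^*$, and in particular $k\geq2$.

Finally, consider a sequence of two-plane points $y\to0$. For each of them choose $j$ with $c\rho_j\leq|y|\leq\rho_{j+2}/2$. We apply Lemma \ref{lem blowup}(3) in the balls $B'_{\rho_j}$, at the scale $C\rho_j^k\geq\delta_j$. Its hypotheses hold along subsequences, by \eqref{eq dm} and since $|v^\pm_{B'_{\rho_j}}|\leq C\rho_j^{5/4}$. We obtain $d_j(y')=o(\rho_j^k)$. By \eqref{eq expansion}, this is (ii).
\end{proof}

\section{Partial regularity of the free boundary}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm 1}]
Let $\mathcal S$ be the set of free boundary points near which the free boundary is not a real analytic hypersurface. It is relatively closed.

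Regular points do not belong to $\mathcal S$. Indeed, by Proposition \ref{prop known}, after a rotation and a rescaling the hodograph transform $v$ is a solution of \eqref{eq v} in $B_1^+$ with small $C^1$ norm. The free boundary is the graph of $v(\cdot,0)$, which is analytic by Proposition \ref{prop analytic}.

By Proposition \ref{prop known}, it remains to bound the dimension of the set $E$ of two-plane points in $\mathcal S$. Suppose that $\mathcal H^\alpha(E)>0$ for some $\alpha>n-2$. By the density theorem for Hausdorff content \cite[Section 3]{Sim83}, there are a point of $E$, which we take to be $0$, and radii $r_i\to0$ such that
\[
\mathcal H^\alpha_\infty\big(r_i^{-1}E\cap\overline{B_1}\big)\geq c>0 .
\]
Since $0\in\mathcal S$, alternative (ii) of Theorem \ref{thm 2} holds there. Together with \eqref{eq decay intro}, it shows that the sets $r_i^{-1}E\cap\overline{B_1}$ eventually lie in any given neighborhood of the compact set
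\[
\{x\in\overline{B_1}:\ x_n=0,\ P(x')=0\}.
\]
As $P\not\equiv0$, this set has dimension at most $n-2$. So it can be covered by finitely many open balls with arbitrarily small sum of $\alpha$-th powers of the radii. This is a contradiction.
\end{proof}

\section{A Schauder lemma}\label{sec7}

\begin{proof}[Proof of Lemma \ref{lem Schauder}]
We use Campanato's method \cite{Gia83}.

\medskip\noindent\emph{Step 1: Constant coefficients.} Let $\cA_0$ be the value of $\cA$ at a point of $\{z=0\}$. It consists of a tangential block $\cA_0'$ and an entry $a\neq0$. Let $U$ solve $\dv(z^s\cA_0\nabla U)=0$ in $B_1^+$, with $\|\nabla U\|_{L^2_s}\leq1$. We claim that
\begin{equation}\label{eq frozen}
\partial_zU(0)=0,\qquad|\nabla U(x)-\nabla U(0)|\leq C|x|\quad\textrm{in }B^+_{1/4}.
\end{equation}
We may assume that $U$ has mean zero. After multiplying by $e^{i\theta}$ the equation is coercive. So Caccioppoli's inequality and difference quotients bound all tangential derivatives of $U$ locally in $H^1_s$. If $M_k(z)$ denotes the norm of $U(\cdot,z)$ in $H^k(B'_{1/2})$, we thus have $\int_0^{1/2}z^sM_k^2\,dz\leq C_k$ for every $k$.

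The equation reads $a\,\partial_z(z^s\partial_zU)=-z^s\cA_0':D^2_{x'}U$. Since the energy is finite and $s>1$, integrating from $z=0$ produces no constant of integration. Hence
\[
\|\partial_zU(\cdot,z)\|_{H^k(B'_{1/2})}\leq Cz^{-s}\int_0^zt^sM_{k+2}(t)\,dt .
\]
By Cauchy--Schwarz the right-hand side is at most $C_kz^{(1-s)/2}$, which gives $M_k\leq C_kz^{-s/2}$ for all $k$. Each further use of the inequality reduces the power of $1/z$ by at least one, so after finitely many steps all the $M_k$ are bounded. Then $|\partial_zU|+|\nabla_{x'}\partial_zU|\leq Cz$ and $|D_{x'}^2U|\leq C$, which proves \eqref{eq frozen}.

\medskip\noindent\emph{Step 2: Boundary points.} Normalize so that the norms on the right-hand side of the estimate add up to $1$. Fix $x_0\in\overline{B'_\rho}\times\{0\}$, and let $\cA_0=\cA(x_0)$. Consider the vectors $p$ such that $(\cA_0p-\bG(x_0))\cdot e_n=0$. For each of them, $W=V-p\cdot x$ solves
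\begin{equation}\label{eq W}
\dv(z^s\cA_0\nabla W)=\dv\Big(z^s\big((\cA_0-\cA)\nabla V+\bG-\bG(x_0)\big)\Big)+z^sg .
\end{equation}
Let $E(t)$ be the minimum, over such $p$, of the quadratic mean of $|\nabla V-p|$ on $B_t(x_0)\cap\{z>0\}$ with weight $z^s$. Let $p_t$ be a minimizer. We compare $W$ with the solution of the homogeneous frozen equation which has the same boundary values. The energy estimate and \eqref{eq frozen} give, for $\theta\leq\frac14$,
\[
E(\theta t)\leq C\theta E(t)+C_\theta\,t\big(E(t)+|p_t|\big)+C_\theta\,t^{1/2},\qquad|p_{\theta t}-p_t|\leq C_\theta E(t).
\]
Fixing $\theta$ small and iterating, we find that $E(t)\leq Ct^{1/2}$. Moreover $p_t$ converges to a vector $p(x_0)$, with $|p(x_0)|\leq C$ and $|p_t-p(x_0)|\leq Ct^{1/2}$.

\medskip\noindent\emph{Step 3: Interior points.} Let $x=x_0+te_n$ with $t$ small. In $B_{t/2}(x)$, the function $V-p(x_0)\cdot x$ solves a uniformly elliptic system with coefficients $(z/t)^s\cA$. Its gradient has quadratic mean at most $Ct^{1/2}$ by Step 2. The vector field on the right-hand side, as in \eqref{eq W}, has size $Ct^{1/2}$ and bounded $C^{1/2}$ seminorm. The classical Schauder estimates give
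\[
|\nabla V(x)-p(x_0)|\leq Ct^{1/2},\qquad[\nabla V]_{C^{1/2}(B_{t/4}(x))}\leq C .
\]
Together with Step 2 and the classical estimates away from $\{z=0\}$, this proves the estimate. It also gives $\nabla V(x_0)=p(x_0)$, which is the condition on $\{z=0\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC71} J. Aguilar, J. M. Combes, \emph{A class of analytic perturbations for one-body Schr\"odinger Hamiltonians}, Comm. Math. Phys. 22 (1971).

\bibitem{AKS} M. Allen, D. Kriventsov, H. Shahgholian, \emph{The free boundary for semilinear problems with highly oscillating singular terms}, preprint (2024).

\bibitem{AP86} H. W. Alt, D. Phillips, \emph{A free boundary problem for semilinear elliptic equations}, J. Reine Angew. Math. 368 (1986).

\bibitem{Ang90} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

\bibitem{Bon01} L. P. Bonorino, \emph{Regularity of the free boundary for some elliptic and parabolic problems I}, Comm. Partial Differential Equations 26 (2001).

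\bibitem{Caf98} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998).

\bibitem{CT25} M. Carducci, G. Tortone, \emph{Smoothness and stability in the Alt--Phillips problem}, arXiv:2507.10336.

\bibitem{CT26} M. Carducci, G. Tortone, \emph{Uniqueness of the blow-up for some Alt--Phillips cones}, arXiv:2606.17015.

\bibitem{DS21} D. De Silva, O. Savin, \emph{On certain degenerate one-phase free boundary problems}, SIAM J. Math. Anal. 53 (2021).

\bibitem{FR26} X. Fern\'andez-Real, \emph{Classification of blow-ups for the Alt--Phillips problem in three dimensions}, arXiv:2606.00538.

\bibitem{FSV} L. Ferreri, L. Spolaor, B. Velichkov, \emph{On the boundary branching set of the one-phase problem}, preprint (2024).

\bibitem{FS19} A. Figalli, J. Serra, \emph{On the fine structure of the free boundary for the classical obstacle problem}, Invent. Math. 215 (2019).

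\bibitem{FK} M. Fotouhi, H. Koch, \emph{Higher regularity of the free boundary in a semilinear system}, Math. Ann. 388 (2024).

\bibitem{FZ} F. Franceschini, W. Zato\'n, \emph{$C^\infty$ partial regularity of the singular set in the obstacle problem}, arXiv:2102.00923.

\bibitem{Gia83} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.

\bibitem{KN77} D. Kinderlehrer, L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa 4 (1977).

\bibitem{Mod85} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{PSU12} A. Petrosyan, H. Shahgholian, N. Uraltseva, \emph{Regularity of Free Boundaries in Obstacle-Type Problems}, American Mathematical Society, 2012.

\bibitem{Phi83} D. Phillips, \emph{A minimization problem and the regularity of solutions in the presence of a free boundary}, Indiana Univ. Math. J. 32 (1983).

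\bibitem{RR} D. Restrepo, X. Ros-Oton, \emph{$C^\infty$ regularity in semilinear free boundary problems}, arXiv preprint (2024).

\bibitem{Sak91} M. Sakai, \emph{Regularity of a boundary having a Schwarz function}, Acta Math. 166 (1991).

\bibitem{Sak93} M. Sakai, \emph{Regularity of free boundaries in two dimensions}, Ann. Scuola Norm. Sup. Pisa 20 (1993).

\bibitem{Sch77} D. G. Schaeffer, \emph{Some examples of singularities in a free boundary}, Ann. Scuola Norm. Sup. Pisa 4 (1977).

\bibitem{SB26} \emph{Second blow-ups and regularity of the singular set in the Alt--Phillips problem}, arXiv:2612.36411.

\bibitem{Sim83} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.

\bibitem{TTV} S. Terracini, G. Tortone, S. Vita, \emph{Higher order boundary Harnack principle via degenerate equations}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{Wei99} G. S. Weiss, \emph{Partial regularity for a minimum problem with free boundary}, J. Geom. Anal. 9 (1999).

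\bibitem{Whi97} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).

\end{thebibliography}

\end{document}
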